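\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}

\begin{document}
\pagestyle{plain}

\title{The Pohozaev constant and regularity of two-dimensional critical points without conformal invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Critical points of conformally invariant variational problems in two dimensions are continuous, by the theorems of H\'elein and Rivi\`ere. We show that invariance under dilations is enough. If the integrand is of class $C^{1,1}$, and is uniformly convex and homogeneous of degree two in the gradient, then every $W^{1,2}$ critical point with values in a closed manifold is H\"older continuous. No minimality, stationarity or closeness to the Dirichlet integrand is assumed. The proof uses the Pohozaev constant of a logarithmic singularity as a Finsler metric on the target, and transports test functions from scale to scale with respect to this metric. An example shows that the homogeneity cannot be omitted.
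\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A variational integral of quadratic growth in two variables leads to a borderline regularity problem. The right hand side of its Euler-Lagrange system is only integrable, which falls just short of giving continuity, and Frehse \cite{F1} showed that systems with this growth can have bounded discontinuous solutions. Minimizers are continuous by the classical work of Morrey \cite{Mo}. For general critical points, the decisive results concern conformally invariant problems, such as harmonic maps and surfaces of prescribed mean curvature. Gr\"uter \cite{Gr} and Schoen \cite{Sc} treated conformal and stationary solutions. H\'elein \cite{H1} proved that all weakly harmonic maps from surfaces are smooth. Rivi\`ere \cite{R} settled Hildebrandt's conjecture for all conformally invariant problems by writing them as $-\Delta u=\Omega\cdot\nabla u$ with an antisymmetric potential.

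Many natural energies, however, are not conformally invariant. Examples are the Oseen-Frank energy of liquid crystals, the energy of maps into Finsler manifolds, and the general quadratic functional
\begin{equation}\label{quad}
\int A^{\alpha\beta}_{ij}(x,u)\,\partial_\alpha u^i\,\partial_\beta u^j\,dx .
\end{equation}
Here the principal part is not the Laplacian, and in general there is neither a holomorphic quadratic differential nor an antisymmetric potential. To our knowledge, the continuity of critical points has remained open even for \eqref{quad} with smooth, positive definite coefficients that do not depend on $x$.

What these energies retain is invariance under dilations, whose conservation law is the Pohozaev identity. Jost, Zhou and Zhu \cite{JZZ} proposed this identity as the substitute for conformal invariance in blow-up analysis. To an isolated singularity $-\frac{\gamma}{2\pi}\log|x|+O(1)$ of a super-Liouville system they attached a {\it Pohozaev constant}, showed that it equals $\gamma^2/4\pi$, and concluded that it is the only obstruction to removability. In this paper we develop their idea for weak solutions whose singular set is not known in advance, and we use it to solve the regularity problem above.

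\medskip

Let us describe the setting. Let $\Omega\subset\R^2$ be open, and let $F(x,y,\xi)$ be a function on $\Omega\times\R^m\times\R^{m\times2}$. We assume that, for some constants $c_0,C_0>0$,
\begin{itemize}
\item[(F1)] $F(x,y,t\xi)=t^2F(x,y,\xi)$ for $t\ge0$;
\item[(F2)] $F(x,y,\xi)-\frac{c_0}2|\xi|^2$ is convex in $\xi$;
\item[(F3)] $F$ is differentiable in $(y,\xi)$, and on $\Omega\times\R^m\times\{|\xi|\le1\}$ the functions $F,F_y,F_\xi$ are bounded by $C_0$ and Lipschitz with constant $C_0$.
\end{itemize}
We study the system
\begin{equation}\label{EL}
\dv F_\xi(x,u,\nabla u)=F_y(x,u,\nabla u)+H(x,u)(\partial_1u,\partial_2u)+g\quad\text{in }\Omega .
\end{equation}
Here $H(x,y):\R^m\times\R^m\to\R^m$ is an alternating bilinear map, bounded and Lipschitz in $(x,y)$ with constant $C_0$. For $H=0$ and $g=0$, this is the Euler-Lagrange system of $\int F(x,u,\nabla u)\,dx$. Our main result is the following.

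\begin{thm}\label{main}
Assume {\rm (F1)--(F3)}, and let $g\in L^s(\Omega,\R^m)$ for some $s>1$. Then every weak solution $u\in W^{1,2}(\Omega,\R^m)$ of \eqref{EL} is locally H\"older continuous in $\Omega$.
\end{thm}

Next, let $N\subset\R^m$ be a smooth closed submanifold with nearest point projection $\Pi$, and let $\beta$ be a smooth two-form on $N$. For $u\in W^{1,2}(\Omega,N)$ consider
\begin{equation}\label{EN}
\mathcal E(u)=\int_\Omega F(x,u,\nabla u)\,dx+\int_\Omega u^*\beta .
\end{equation}
We call $u$ a critical point if the first variation vanishes along $\Pi(u+t\varphi)$ for all $\varphi\in C_c^\infty(\Omega,\R^m)$. In Section \ref{global} we deduce

\begin{thm}\label{manifold}
Let $F$ be a $C^{1,1}_{loc}$ function on $\Omega\times(TN\oplus TN)$ that is positively homogeneous of degree two and uniformly convex on the fibres. Then every critical point $u\in W^{1,2}(\Omega,N)$ of \eqref{EN} is locally H\"older continuous. If $F$ is smooth and is a quadratic form on each fibre, then $u$ is smooth.
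\end{thm}

For the Dirichlet integrand this is the theorem of H\'elein and Rivi\`ere, although \cite{R} needs less smoothness of $N$ and $\beta$. For another recent approach to sphere-valued maps, see \cite{D}. Theorem \ref{manifold} allows arbitrarily strong anisotropy, and we mention two cases.

The first is the Oseen-Frank energy of $u:\Omega\to S^2$,
$$\int k_1(\dv u)^2+k_2(u\cdot\curl u)^2+k_3|u\times\curl u|^2\,dx .$$
As in \cite{HKL}, adding $\min_ik_i$ times the null Lagrangian ${\rm tr}(\nabla u)^2-(\dv u)^2$ makes the integrand positive definite. Hence all weak solutions on planar domains are smooth, for all $k_1,k_2,k_3>0$. The second is the energy of maps into a closed manifold with a smooth, strongly convex Finsler metric $\Phi$, not necessarily reversible. Here $F(y,\xi)=\int_{S^1}\Phi^2(y,\xi\nu)\,d\nu$, and all weakly harmonic maps are H\"older continuous.

The homogeneity is essential, even when the integrand is smooth and independent of $x$. The following is a variant of an example of Frehse \cite{F2}, in which the integrand depends on $x$ in a non-smooth way.

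\begin{prop}\label{example}
There is a smooth function $F(y,\xi)$ on $(\R/2\pi\Z)\times\R^2$ with
$$\tfrac12 I\le F_{\xi\xi}\le 2I,\qquad |F|+|F_y|+|F_{yy}|\le C|\xi|^2,\qquad |F_{y\xi}|\le C|\xi|,$$
for which the discontinuous circle-valued map $\log\log\frac1{|x|}$ is a $W^{1,2}$ critical point near $0$.
\end{prop}

\medskip

We now explain the method. The system with coefficients frozen at $p=(x,y)$ has solutions $a\log r+w(\theta)$, and we denote their Pohozaev constant by $L(p,a)$. This function is homogeneous and uniformly convex in $a$. Its square root is therefore a norm, possibly non-symmetric, of the flux of $F_\xi$ through a circle. Heuristically, this norm is conserved along a neck, by the Pohozaev identity, and its total does not decrease when a neck splits into several necks, by the triangle inequality. So flux cannot be lost on the way to small scales. But no flux is left in the limit, because the right hand side of \eqref{EL} is an integrable function. Hence the flux was negligible from the start.

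Two difficulties have to be overcome. First, the Pohozaev identity is not available for a weak solution. We use it only through an algebraic property of $L$ (Section \ref{pohozaev}), from which we build bounded test functions (Section \ref{remove}). Second, the necks may form an infinite tree. In Sections \ref{local} and \ref{neck} we show that the errors over the whole tree are bounded by a small multiple of $\|\nabla u\|_{L^{2,\infty}}$.

Several ingredients come from earlier work. The decay of the $L^{2,\infty}$ norm is H\'elein's scheme \cite{H2}, and our test functions take the place of his moving frames. Their construction by induction on scales resembles Tao's gauge for wave maps \cite{T}. Subadditivity under merging underlies the ball constructions of Jerrard \cite{Je} and Sandier \cite{Sa}. In linear elasticity, $L$ is the $M$-integral of a dislocation \cite{Ric}. We also use Lipschitz truncation \cite{AF} and the perturbation argument of Meyers \cite{Me}.

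\section{Invariance of the system and special solutions}\label{special}

In this section we record the scaling of \eqref{EL} and construct the logarithmic solutions. The letters $c,C$ denote positive constants that depend only on $m,c_0,C_0$. We write $p=(x,y)$ and
$$G(p,\xi)=F_y(p,\xi)+H(p)(\xi e_1,\xi e_2).$$
By (F1) and (F3), $F_\xi$ and $G$ vanish at $\xi=0$, and
\begin{equation}\label{lip}
\begin{split}
|F_\xi(p,\xi)-F_\xi(p',\xi')|&\le C|\xi-\xi'|+C|p-p'||\xi|,\\
|G(p,\xi)-G(p',\xi')|&\le C(|\xi|+|\xi'|)|\xi-\xi'|+C|p-p'||\xi|^2 .
\end{split}
\end{equation}
By (F2), $F_\xi$ is strongly monotone. After multiplying the system by a small constant, we may therefore assume that
\begin{equation}\label{near}
|\xi-\xi'-(F_\xi(p,\xi)-F_\xi(p,\xi'))|\le k|\xi-\xi'|\quad\text{with a constant }k<1 .
\end{equation}

If $u$ solves \eqref{EL} and $0<r\le1$, then $u(x_0+rx)$ solves a system of the same form with the same constants, and with $g$ replaced by $r^2g(x_0+rx)$. This scaling preserves $\|\nabla u\|_{L^2}$, $\|g\|_{L^1}$ and
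$$\|\nabla u\|_{L^{2,\infty}}=\sup_{t>0}\,t\,|\{|\nabla u|>t\}|^{1/2}.$$

Let $\nu=(\cos\theta,\sin\theta)$ and $\tau=(-\sin\theta,\cos\theta)$. For $a\in\R^m$ define
\begin{equation}\label{cell}
L(p,a)=\min\Big\{\int_0^{2\pi}F(p,a\otimes\nu+w'\otimes\tau)\,d\theta:\ w\in W^{1,2}(S^1,\R^m)\Big\}.
\end{equation}
By (F2) there is a unique minimizer $w$ of mean zero. In polar coordinates we set
$$\Gamma_{p,a}=a\log r+w(\theta),\qquad \Xi=a\otimes\nu+w'\otimes\tau,\qquad\text{so that }\nabla\Gamma_{p,a}=\Xi(\theta)/r .$$

\begin{prop}\label{logsol}
The function $L$ is positively homogeneous of degree two in $a$, and $L-\pi c_0|a|^2$ is convex in $a$. The functions $L,L_y,L_a$ are bounded and Lipschitz on $\{|a|\le1\}$. Moreover $|a|\le|\Xi|\le C|a|$, and
\begin{align}
-\int_{\R^2}F_\xi(p,\nabla\Gamma_{p,a}):\nabla\varphi\,dx&=L_a(p,a)\cdot\varphi(0),\label{flux}\\
\int_0^{2\pi}G(p,\Xi)\,d\theta&=L_y(p,a),\label{source}
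\end{align}
for every Lipschitz map $\varphi$ with compact support.
\end{prop}

\begin{proof}
Homogeneity is clear. The integral in \eqref{cell} minus $\pi c_0|a|^2$ is jointly convex in $(a,w)$, so its minimum over $w$ is convex in $a$. Comparison with $w=0$ gives $\|\Xi\|_{L^2}\le C|a|$. The Euler-Lagrange equation of \eqref{cell} says that $F_\xi(p,\Xi)\tau$ is constant, and this constant is then $O(|a|)$. Hence
$$c_0|w'|^2\le\big(F_\xi(p,\Xi)-F_\xi(p,a\otimes\nu)\big)\tau\cdot w'\le C|a||w'|,$$
which gives the pointwise bound.

Subtract the equations for two parameters $(p,a)$, $(\tilde p,\tilde a)$ and test with the difference of the minimizers. By (F2) and \eqref{lip},
$$\|\Xi-\tilde\Xi\|_{L^2}\le C|a-\tilde a|+C|a||p-\tilde p| .$$
Using each minimizer as a competitor for the other problem, we find that $L$ is Lipschitz on $\{|a|\le1\}$ and differentiable in $(y,a)$, with
$$L_a=\int_0^{2\pi}F_\xi(p,\Xi)\nu\,d\theta,\qquad L_y=\int_0^{2\pi}F_y(p,\Xi)\,d\theta .$$
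These expressions are Lipschitz by the last estimate. Since $H(\Xi e_1,\Xi e_2)=H(a,w')$ has mean zero, \eqref{source} follows. Finally, the integral in \eqref{flux} equals
$$\int_0^\infty\!\!\int_0^{2\pi}\Big(F_\xi(p,\Xi)\nu\cdot\partial_r\varphi+F_\xi(p,\Xi)\tau\cdot\frac{\partial_\theta\varphi}r\Big)d\theta\,dr .$$
The first term gives $-L_a\cdot\varphi(0)$. The second vanishes because $F_\xi(p,\Xi)\tau$ is constant.
\end{proof}

\section{The Pohozaev constant and transport of test vectors}\label{pohozaev}

This section contains the cancellation on which the proof rests. We first adapt the definition of \cite{JZZ} to the frozen integrand.

\begin{df}
The {\em Pohozaev constant} of a map $v$ on $\partial B_r$, with respect to $F(p,\cdot)$, is
$$\mathcal C(v,r)=r\int_{\partial B_r}\big(F_\xi(p,\nabla v)\nu\cdot\partial_\nu v-F(p,\nabla v)\big)\,ds .$$
\end{df}

By Proposition \ref{logsol} and Euler's relation, for every $r>0$,
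\begin{equation}\label{poho}
\mathcal C(\Gamma_{p,a},r)=L_a(p,a)\cdot a-L(p,a)=L(p,a)\ge\pi c_0|a|^2 .
\end{equation}
For $F=\frac12|\xi|^2$ and $a=-\gamma/2\pi$, this is the value $\gamma^2/4\pi$ of \cite{JZZ}.

Suppose that the base point $y$ moves with velocity $a$, and a test vector $v$ with velocity $b$. The first expression in the next lemma is then the derivative of $L(p,v)$. The second is the first variation of $L(p,a)$ in the direction $v$.

\begin{lm}\label{transport}
For all $p$ and all $a,v\in\R^m$ there is $b\in\R^m$ with $|b|\le C|a||v|$ such that
\begin{align}
L_y(p,v)\cdot a+L_a(p,v)\cdot b&\ge0,\label{t1}\\
L_y(p,a)\cdot v+L_a(p,a)\cdot b&\le0.\label{t2}
\end{align}
\end{lm}

\begin{proof}
If $a=0$ or $v=0$, take $b=0$. The inequalities are preserved under $(a,v,b)\mapsto(sa,tv,stb)$ for $s,t>0$, so we may assume $L(p,a)=L(p,v)=1$. Put
$$b_0=-\tfrac12(L_y(p,a)\cdot a)\,a,\qquad d=|v-a| .$$
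If $v=a$, which is the direction of the Pohozaev multiplier, the two expressions coincide and vanish for $b=b_0$. Since $L_y$ and $L_a$ are Lipschitz, for general $v$ both are $O(d)$ when $b=b_0$. Uniform convexity and $L(p,a)=L(p,v)$ give
$$L_a(p,v)\cdot(v-a)\ge\pi c_0d^2,\qquad L_a(p,a)\cdot(v-a)\le-\pi c_0d^2 .$$
So for $d>0$ we can take $b=b_0+C(v-a)/d$ with $C$ large.
\end{proof}

\section{The local system}\label{local}

In this section we compare a weak solution with more regular functions and with logarithmic solutions. From here to the end of Proposition \ref{key}, $u$ is a weak solution of \eqref{EL} on $B_{10}$. We put
$$\sigma=F_\xi(x,u,\nabla u),\qquad f=G(x,u,\nabla u)+g,\qquad d\mu=(|\nabla u|^2+|g|)\,dx,$$
so that $\dv\sigma=f$ and $|f|\,dx\le C\,d\mu$. We extend $|\nabla u|$ and $\mu$ by zero outside $B_{10}$. Let
$$E=\mu(B_{10}),\qquad\omega=\|\nabla u\|_{L^{2,\infty}(B_{10})}\le E^{1/2}.$$
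We assume that $\omega>0$ and $E\le\eps_0$, where $\eps_0<1$ will be a small constant. For every measurable set $S$,
\begin{equation}\label{weak}
\int_S|\nabla u|^t\le C_t\,\omega^t|S|^{1-t/2},\qquad1\le t<2 .
\end{equation}
The Hardy-Littlewood maximal operator is denoted by $M$, and $tD$ is the concentric dilate of a disc or square $D$.

Let $\K(z)=z/(2\pi|z|^2)$, and let $\PP V=\K*\dv V$ be the orthogonal projection of $L^2$ onto gradients. For $r>0$ and exponents $q,\gamma$ consider the norm
$$\|V\|_{X_r}=\Big\||z|^{1-2/q}\min\Big\{\frac{|z|}r,\frac r{|z|}\Big\}^{\gamma}\,V\Big\|_{L^q(\R^2)} .$$

\begin{lm}\label{proj}
There are $q\in(\frac32,2)$ and $\gamma\in(0,\frac16)$ such that $\PP$ has norm less than $1/k$ on $L^q$, on the dual space $L^{q'}$, and on $X_r$. The last norm does not depend on $r$.
\end{lm}

\begin{proof}
By scaling let $r=1$. For $(q,\gamma)=(\frac32,\frac16)$, the space $X_1$ is $L^{3/2}$ with the $A_1$ weight $\min\{|z|^{-1/4},|z|^{-3/4}\}$. The singular integral $\PP$ is thus bounded on all three spaces \cite[Ch.~V]{St}, say by $C$. On $L^2$ its norm is one. Interpolation with change of measure \cite{SW} gives the bound $C^t$ for $\frac1q=\frac12+\frac t6$ and $\gamma=\frac t6$. Take $t>0$ small.
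\end{proof}

We fix these exponents. To measure the flux in an open set $D$, we use the scale invariant quantity
$$[f]_D=\sup\Big\{\Big|\int f\cdot\varphi\Big|:\ \varphi\in\Lip_c(D,\R^m),\ \Lip(\varphi)\,|\{\varphi\ne0\}|^{1/2}\le1\Big\}.$$
Every Lipschitz map on $\R^2$ that vanishes outside a set of finite measure satisfies
\begin{equation}\label{sup}
\|\varphi\|_{L^\infty}\le\Lip(\varphi)\,|\{\varphi\ne0\}|^{1/2}.
\end{equation}
In particular $[f]_D\le C\mu(D)$.

\begin{lm}\label{split}
Let $D\subset B_{10}$ be an open disc or square of diameter $r$. Then $\nabla u=V_1+V_2$ on $\frac23D$, where
$$r^{1-2/q'}\|V_1\|_{L^{q'}}\le\frac Cr\int_D|\nabla u|+C[f]_D,\qquad\|V_2\|_{L^{2,\infty}}\le C[f]_D .$$
\end{lm}

\begin{proof}
We use only $\dv\sigma=f$ and $|\nabla u-\sigma|\le k|\nabla u|$, so we may rescale to $r=1$. Let $\eta\in C_c^\infty(D)$ be a fixed cutoff. We first claim that
\begin{equation}\label{dual}
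\|\K*(\eta f)\|_{L^{2,\infty}}\le C[f]_D .
\end{equation}
For a bounded measurable set $S$, we have $\int_S|\K*(\eta f)|=\int\eta f\cdot\phi$, where $\phi(z')=\int V(z)\K(z-z')\,dz$ for some $V$ with $|V|\le1_S$. The map $\phi$ is continuous and tends to zero at infinity, and $\|\nabla\phi\|_{L^t}\le C|S|^{1/t}$ for $t=\frac32,3$. Hence the sets $S_i=\{M|\nabla\phi|>2^i\}$ satisfy
$$\sum_{i\in\Z}2^i|S_i|^{1/2}\le C|S|^{1/2}.$$
The restriction of $\phi$ to $\R^2\setminus S_i$ has a $C2^i$-Lipschitz extension $\phi_i$. The difference $\phi_{i+1}-\phi_i$ vanishes outside $S_i$. By \eqref{sup}, the series $\sum_i(\phi_{i+1}-\phi_i)$ converges uniformly. Its sum differs from $\phi$ by a constant and tends to zero at infinity, so it equals $\phi$. The map $\eta(\phi_{i+1}-\phi_i)$ has Lipschitz constant at most $C2^i(1+|S_i|^{1/2})$, and is nonzero on a set of measure at most $\min\{|S_i|,1\}$. Its pairing with $f$ is therefore at most $C2^i|S_i|^{1/2}[f]_D$. Summation proves \eqref{dual}.

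Write $\nabla u-\sigma=\mathbb B\nabla u$, where $\mathbb B$ is a measurable field of linear maps of norm at most $k$, equal to zero outside $D$. For any constant $\bar u$,
$$(I-\PP\mathbb B)\nabla(\eta(u-\bar u))=\K*(\eta f)+W,$$
where
$$W=\K*(\sigma\nabla\eta)+\PP\big((I-\mathbb B)((u-\bar u)\otimes\nabla\eta)\big).$$
By Lemma \ref{proj}, the Neumann series for $(I-\PP\mathbb B)^{-1}$ converges on $L^q$ and $L^{q'}$, and by interpolation on $L^{2,\infty}$.

First take $\eta=1$ on $\frac56D$, and let $\bar u$ be the mean over $D$. Then $\|W\|_{L^{2,\infty}}\le C\int_D|\nabla u|$, so
$$\|\nabla u\|_{L^{2,\infty}(\frac56D)}\le C\int_D|\nabla u|+C[f]_D .$$
Now take $\eta$ supported in $\frac56D$ and equal to one on $\frac23D$, and let $\bar u$ be the mean over $\frac56D$. The Sobolev and Hardy-Littlewood-Sobolev inequalities give $\|W\|_{L^{q'}}\le C\|\nabla u\|_{L^{2,\infty}(\frac56D)}$. The lemma follows with $V_1=(I-\PP\mathbb B)^{-1}W$ and $V_2=(I-\PP\mathbb B)^{-1}\K*(\eta f)$.
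\end{proof}

For the second comparison, let $A(x,r)=\{z:r/2<|z-x|<2r\}$, $\alpha=\gamma/2$, and
$$P(x,r)=\sum_{i\in\Z}2^{-\alpha|i|}\min\{\mu(A(x,2^ir)),\omega\}+\omega r^\alpha .$$
Energy concentrated very near $x$ contributes little to $P(x,r)$. The truncation at $\omega$ will be needed in Lemma \ref{pack}.

\begin{lm}\label{approx}
Let $x\in B_5$, $T\ge4$ and $0<r\le1/(2T)$. Let $y$ be the mean of $u$ over $A(x,r)$, and $p=(x,y)$. Then there is $a\in\R^m$ such that
$$\frac1r\int_{B_{Tr}(x)}|\nabla u(z)-\nabla\Gamma_{p,a}(z-x)|\,dz\le C_T\,P(x,r).$$
\end{lm}

\begin{proof}
Translate $x$ to the origin. Put $X=X_r$, $A_i=A(0,2^ir)$ and $m_i=\min\{\mu(A_i),\omega\}$. Let $\psi_i\in C_c^\infty(A_i)$ be a partition of unity on $\R^2\setminus\{0\}$ with $|\nabla\psi_i|\le C/(2^ir)$. By uniform convexity we can define $a$ by
$$L_a(p,a)=\sum_{i\le0}\int\psi_if .$$
Integration by parts and \eqref{weak} give $|a|\le C\omega$.

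Let $w=u-\Gamma_{p,a}-{\rm const}$ have mean zero on $B_1\setminus B_{1/2}$, and let $\tilde\sigma=\sigma-F_\xi(p,\nabla\Gamma_{p,a})$. Take $\eta\in C_c^\infty(B_1)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{1/2}$. By \eqref{lip} and \eqref{near},
$$|\nabla(\eta w)-\eta\tilde\sigma|\le k|\nabla(\eta w)|+R,\qquad R=2|w||\nabla\eta|+C\eta(|z|+|u-y|)|\nabla u| .$$
We have $\nabla(\eta w)\in L^{2,\infty}\subset X$ and $\PP\nabla(\eta w)=\nabla(\eta w)$. So Lemma \ref{proj} allows us to absorb the first term:
\begin{equation}\label{absorb}
\|\nabla(\eta w)\|_X\le C\|R\|_X+C\|\K*\dv(\eta\tilde\sigma)\|_X .
\end{equation}

Let $\omega_i=\|\nabla u\|_{L^{2,\infty}(A_i)}$, so that $\omega_i^2\le m_i$. If $A_i$ meets $B_1$, the Sobolev-Poincar\'e inequality along the chain from $A_0$ to $A_i$ bounds the $L^t$ mean of $|u-y|$ over $A_i$ by $C_t\sum_{|l|\le|i|}\omega_l$, for every $t<\infty$. H\"older's inequality now gives
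$$\|R\|_X\le C\omega r^\gamma+C\sum_i2^{-\gamma|i|}\omega_i\sum_{|l|\le|i|}\omega_l\le CP(0,r).$$

By \eqref{flux},
$$\dv(\eta\tilde\sigma)=\tilde\sigma\nabla\eta+\sum_i\Big(\eta\psi_if-1_{\{i\le0\}}\Big(\int\eta\psi_if\Big)\delta_0\Big).$$
For $z'\in A_i$ we have
\begin{equation}\label{kernel}
\|\K(\cdot-z')-1_{\{i\le0\}}\K\|_X\le C2^{-\gamma|i|}.
\end{equation}
To see this, bound the minimum in the norm by $|z|/r$ if $i\le0$ and by $r/|z|$ if $i>0$, and rescale to $|z'|=1$. The resulting integrals converge because $q<2$ and $0<\gamma<1$.

By \eqref{kernel}, the term $\tilde\sigma\nabla\eta$ contributes at most $C\omega r^\gamma$ to \eqref{absorb}, and the $i$-th term of the sum contributes at most $C2^{-\gamma|i|}\mu(A_i)$. We can also write
$$\eta\psi_if=\dv(\eta\psi_i\sigma)-\sigma\nabla(\eta\psi_i).$$
Here $\|\eta\psi_i\sigma\|_X\le C2^{-\gamma|i|}\omega$ and $\|\sigma\nabla(\eta\psi_i)\|_{L^1}\le C\omega$ by \eqref{weak}. So the $i$-th term in fact contributes at most $C2^{-\gamma|i|}m_i$. Thus $\|\nabla(\eta w)\|_X\le CP(0,r)$, and H\"older's inequality on $B_{Tr}$ finishes the proof.
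\end{proof}

\section{Neck domains}\label{neck}

In this section we show that, up to a summable error, the sets where $\nabla u$ is large lie in discs on which $u$ is close to a logarithmic solution. We begin with a weighted form of the fact that a tree has fewer branch points than leaves. The side length of a dyadic square $Q$ is denoted by $\ell_Q$.

\begin{lm}\label{pack}
For the dyadic squares $Q$ with $\ell_Q\le1$ and $\mu(3Q)>0$, one can choose points $x_Q\in3Q$ such that
$$\sum_Q\min\{\mu(3Q),\omega\}\,P(x_Q,\ell_Q)\le C\omega E .$$
\end{lm}

\begin{proof}
Choose $x_Q$ so that $P(x_Q,\ell_Q)$ is at most the $\mu$-mean of $P(\cdot,\ell_Q)$ over $3Q$. The terms $\omega\ell_Q^\alpha$ contribute at most $\omega\sum_Q\mu(3Q)\ell_Q^\alpha\le C\omega E$. The concave function $h(t)=\omega(1-e^{-t/\omega})$ is comparable to $\min\{t,\omega\}$. It therefore suffices to prove, for each $i\in\Z$, that
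$$\Sigma_i:=\sum_Q\frac{h(\mu(3Q))}{\mu(3Q)}\int_{3Q}h\big(\mu(A(x,2^i\ell_Q))\big)\,d\mu(x)\le C(1+|i|)\,\omega E .$$

Translate the dyadic grid by a vector chosen uniformly in $[0,2^{|i|+5})^2$. For a square $R$ of the translated grid, let $\hat R$ be its ancestor $J=2|i|+7$ generations up. Suppose that $R$ contains $x$ and has side $2^{-|i|-2}\ell_Q$. Then $R$ is disjoint from $A(x,2^i\ell_Q)$, while $\hat R$ contains this annulus with probability at least $(7/8)^2$. By concavity,
$$\frac{h(\mu(3Q))}{\mu(3Q)}\,\mu(R\cap3Q)\le h(\mu(R)).$$
Each $R$ meets $3Q$ for a bounded number of squares $Q$ of the corresponding size. Hence $\Sigma_i$ is at most $C$ times the expectation of
\begin{equation}\label{pairs}
\sum_Rh(\mu(R))\,h(\mu(\hat R\setminus R)).
\end{equation}

Fix the translated grid and one of its squares $D$. Mark the squares $R$ with $\hat R=D$ independently, with probabilities $h(\mu(R))/\omega$, and let $Z$ be the number of marked squares. Taking expectations in $Z1_{\{Z\ge2\}}\le2(Z-1_{\{Z\ge1\}})$ gives
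$$\sum_{\hat R=D}h(\mu(R))\,h(\mu(D\setminus R))\le2\omega\Big(\sum_{\hat R=D}h(\mu(R))-h(\mu(D))\Big).$$
The sum of $h(\mu(R))$ over any one generation lies in $[0,E]$. So the right hand sides telescope when we sum over $D$, and \eqref{pairs} is at most $2J\omega E$.
\end{proof}

Fix $\lambda_0\ge\frac12$, and let $\lambda_j=2^j\lambda_0$ for $j\ge0$. No constant below depends on $\lambda_0$. Consider the dyadic squares with
\begin{equation}\label{stop}
\int_{3Q}|\nabla u|>\frac{\lambda_j\ell_Q^2}{100}.
\end{equation}
By \eqref{weak} they satisfy
\begin{equation}\label{small}
s_Q:=\lambda_j\ell_Q\le C\omega,
\end{equation}
so they are small when $\eps_0$ is small. Let $\F_j$ be the family of the maximal ones that lie in $[-3,3)^2$, and let $U_j$ be their union. If $Q\in\F_j$, then \eqref{stop} fails for all ancestors of $Q$. Using the parent, and the ancestor with side in $[2r,4r)$, we get
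\begin{equation}\label{max}
\int_{3Q}|\nabla u|\le\frac{\lambda_j\ell_Q^2}{25},\qquad\int_{B_r(x)}|\nabla u|\le\frac{\lambda_jr^2}6\quad\text{for }x\in3Q,\ r\ge\ell_Q .
\end{equation}
In particular a square belongs to $\F_j$ for at most two values of $j$. We always regard it as carrying its level $j$. Since $U_j\subset\{M|\nabla u|>c\lambda_j\}$,
\begin{equation}\label{levels}
\lambda_j^2|U_j|\le C\omega^2,\qquad\sum_j\lambda_j^2|U_j|\le CE .
\end{equation}

We use four parameters: a large integer $n\ge8$, a small $\delta>0$, a large $\Lambda\ge3$, and a small $\eps>0$. The constants $c,C$ do not depend on them, whereas $C_*$ may depend on $n,\delta,\Lambda$. We choose $n,\delta,\Lambda$ first, then $\eps$, and finally $\eps_0$.

\begin{df}
A square $Q\in\F_j$ is {\em heavy} if $\mu(3Q)\ge\delta s_Q$. In that case let $B_Q=B_{\Lambda\ell_Q}(x_Q)$, with $x_Q$ from Lemma \ref{pack}. Let $p_Q=(x_Q,y_Q)$ and $a_Q$ be given by Lemma \ref{approx} with $r=\ell_Q$ and $T=20\Lambda$. Put $\Gamma_Q=\Gamma_{p_Q,a_Q}(\cdot-x_Q)$ and
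$$d_Q=\frac1{\ell_Q}\int_{20B_Q}|\nabla u-\nabla\Gamma_Q|+s_Q(s_Q+\ell_Q).$$
A heavy square is a {\em neck square} if $d_Q\le\eps s_Q$.
\end{df}

For heavy squares, $s_Q\le C_*\min\{\mu(3Q),\omega\}$ and $d_Q\le C_*P(x_Q,\ell_Q)+s_Q^2$. Also $\sum s_Q^3\le C\omega E$ by \eqref{small} and \eqref{levels}. Lemma \ref{pack} therefore gives
\begin{equation}\label{cost}
\sum_j\ \sum_{Q\in\F_j\text{ heavy}}s_Qd_Q\le C_*\omega E .
\end{equation}

Let $Q_0=[-2,2)^2$. When one square is fixed, we drop the index $Q$ from $s,\ell,d,a,p,\Gamma$.

\begin{lm}\label{necklm}
There is a constant $C_1$, independent of the four parameters, such that every neck square $Q\in\F_j$ has the following properties.
\begin{itemize}
\item[(i)] We have $cs\le|a|\le Cs$, and $|\nabla\Gamma|<\lambda_j$ outside $\frac12B_Q$. Moreover
$$\int_{20B_Q}|u-y_Q|\le C_*s\ell^2,\qquad\int_{20B_Q}|\sigma-F_\xi(p,\nabla\Gamma)|\le C_*\ell d .$$
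\item[(ii)] For $i\ge0$, the squares of $\F_{j+i}$ that lie in $5B_Q$ but not in $B_{C_12^{-i}\ell}(x_Q)$ have total area at most $Csd/\lambda_j^2$.
\item[(iii)] If $5B_Q$ meets $Q_0$, then $B_{C_12^{-n}\ell}(x_Q)\subset B_R$ for some heavy $R\in\F_{j+n}$.
\end{itemize}
\end{lm}

\begin{proof}
(i) By \eqref{stop} and \eqref{max}, the integral of $|\nabla u|$ over $B_{5\ell}(x_Q)\supset3Q$ is comparable to $s\ell$. That of $|\nabla\Gamma|$ is comparable to $|a|\ell$, and the two differ by at most $\eps s\ell$. This gives the bounds for $|a|$, and the bound for $\nabla\Gamma$ if $\Lambda$ is large. The first integral estimate is Poincar\'e's inequality combined with \eqref{max}. Hardy's inequality in $W^{1,1}$ of a disc then gives
$$\int_{20B_Q}\frac{|u-y_Q|}{|z-x_Q|}\,dz\le C_*s\ell .$$
Since $|\nabla\Gamma|\le Cs/|z-x_Q|$, the second integral estimate follows from \eqref{lip}.

(ii) Let $R\in\F_{j+i}$ lie in $5B_Q$, so that $3R\subset20B_Q$. We have
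\begin{equation}\label{modelint}
\int_{3R}|\nabla\Gamma|\le\frac{Cs\,\ell_R^2}{\ell_R+\dist(x_Q,R)} .
\end{equation}
If $R\not\subset B_{C_12^{-i}\ell}(x_Q)$ and $C_1$ is large, this is at most $\lambda_{j+i}\ell_R^2/200$. By \eqref{stop}, $R$ is then contained in $\{M(1_{20B_Q}|\nabla u-\nabla\Gamma|)>c\lambda_j\}$. This set has area at most $C\ell d/\lambda_j=Csd/\lambda_j^2$.

(iii) Put $r=2^{-n}\ell$, so that $\lambda_{j+n}r=s$. A dyadic square $R'\ni x_Q$ with $\ell_{R'}\le\ell$ satisfies
$$\int_{3R'}|\nabla u|\ge2\pi|a|\ell_{R'}-\eps s\ell .$$
So \eqref{stop} holds for $R'$ at level $j+n$, provided $\ell_{R'}$ is a small fixed multiple of $r$ and $2^n\eps$ is small. Hence $x_Q$ lies in some $R\in\F_{j+n}$ with $\ell_R\ge cr$. Since $3R\subset B_{3\ell_R}(x_Q)$ and $n\ge8$, \eqref{max} excludes $\ell_R\ge\ell$. Now \eqref{stop} and \eqref{modelint} give $\lambda_{j+n}\ell_R^2\le Cs\ell_R+C\eps s\ell$, and so $\ell_R\le Cr$.

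Take a cutoff $\psi$ supported in $B_{\ell_R}(x_Q)\subset3R$, with $0\le\psi\le1$, $\psi(x_Q)=1$ and $|\nabla\psi|\le C/\ell_R$. By \eqref{flux} and (i),
$$\Big|\int\psi f-L_a(p,a)\Big|\le C_*\eps s .$$
By \eqref{poho}, $|L_a(p,a)|\ge cs$. So $\mu(3R)\ge cs\ge c's_R$ when $\eps$ is small, and $R$ is heavy if $\delta\le c'$. Finally $|x_Q-x_R|\le3\ell_R$ and $r\le C\ell_R$, which gives the inclusion when $\Lambda$ is large.
\end{proof}

By Vitali's lemma, there is a family $\mathcal S_j$ of heavy squares of $\F_j$ whose discs $B_Q$ are disjoint, and such that the disc of every heavy square of $\F_j$ lies in $5B_Q$ for some $Q\in\mathcal S_j$. Let $\N_j$ be the family of neck squares in $\mathcal S_j$. Let $Y_j$ be the union of the squares of $\F_j$ that lie in $Q_0$ and are not contained in $\frac12B_Q$ for any $Q\in\N_j$.

\begin{prop}\label{necks}
The parameters can be fixed, depending only on $m,c_0,C_0$, so that
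$$\sum_{j\ge0}\Big(\lambda_j^2|Y_j|+\sum_{Q\in\N_j}s_Qd_Q\Big)\le C(\omega E+\omega^2).$$
\end{prop}

\begin{proof}
Call a square of $\F_j$ {\em free} if it lies in $Q_0$ and is not contained in $5B_Q$ for any $Q\in\mathcal S_j$. Free squares are not heavy. Let $z_j$ be $\lambda_j^2$ times their total area, and let $D_j=\sum_{Q\in\mathcal S_j}s_Qd_Q$. We claim that
\begin{equation}\label{rec}
z_{j+n}\le\tfrac12z_j+C_*\eps^{-1}D_j .
\end{equation}
Every free square of level $j+n$ lies in a square of $\F_j$. So it lies in a free square of level $j$, or in $5B_Q$ with $Q\in\mathcal S_j$.

\medskip
\noindent{\bf Case I:} $Q\in\F_j$ is free. By \eqref{max}, the squares $R\in\F_{j+n}$ inside $Q$ are proper subsquares, so $3R\subset2Q$. They therefore lie in $\{M(1_{2Q}|\nabla u|)>c\lambda_{j+n}\}$. Apply Lemma \ref{split} on $3Q$, where $[f]_{3Q}\le C\delta s_Q$. The bounds for $M$ on $L^{q'}$ and $L^{2,\infty}$ give
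$$\lambda_{j+n}^2|U_{j+n}\cap Q|\le C\big(2^{n(2-q')}+\delta^2\big)s_Q^2\le\tfrac12\lambda_j^2|Q|,$$
if $n$ is large and $\delta$ is small.

\medskip
\noindent{\bf Case II:} $Q\in\mathcal S_j\setminus\N_j$. Then $\lambda_{j+n}^2|5B_Q|\le C_*s_Q^2\le C_*\eps^{-1}s_Qd_Q$.

\medskip
\noindent{\bf Case III:} $Q\in\N_j$. By Lemma \ref{necklm}(iii), no free square of level $j+n$ lies in $B_{C_12^{-n}\ell_Q}(x_Q)$. By Lemma \ref{necklm}(ii), the free squares inside $5B_Q$ thus contribute at most $C_*s_Qd_Q$ to $z_{j+n}$.

\medskip
This proves \eqref{rec}. We sum it over $j$, using \eqref{levels} for $z_0,\dots,z_{n-1}$ and \eqref{cost} for $D_j$. The result is
$$\sum_jz_j\le C_*\omega^2+C_*\eps^{-1}\omega E .$$
Finally, each square in $Y_j$ is free or lies in some $5B_Q$ with $Q\in\mathcal S_j$. Take $\Lambda\ge2C_1$. Then Case II and Lemma \ref{necklm}(ii) with $i=0$ give $\lambda_j^2|Y_j|\le z_j+C_*\eps^{-1}D_j$. Together with \eqref{cost}, this proves the proposition.
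\end{proof}

\section{The flux estimate and removability of singularities}\label{remove}

With the neck decomposition at hand, we can use the Pohozaev constant to estimate the flux. Constants may now depend on the parameters of Section \ref{neck}.

\begin{prop}\label{key}
If $\eps_0$ is small enough, then
$$[f]_{B_1}\le CE^{1/4}\omega+C\|g\|_{L^1(B_{10})} .$$
\end{prop}

\begin{proof}
Let $\varphi\not\equiv0$ be a test map in the definition of $[f]_{B_1}$. We apply Section \ref{neck} with $\lambda_0=|\{\varphi\ne0\}|^{-1/2}\ge\frac12$. Then $|\varphi|\le1$ and $\Lip(\varphi)\le\lambda_0$.

We need a Lipschitz truncation of $u$ that can be computed accurately in the necks. Define
$$\rho_j(x)=\sup_{r\ge0}\Big\{2\Big(\lambda_j^{-1}\int_{B_r(x)}|\nabla u|\Big)^{1/2}-r\Big\}.$$
For $x\in B_6$ let $u_j(x)$ be the mean of $u$ over $B_{\rho_j(x)}(x)$, understood as a limit when $\rho_j(x)=0$.

\medskip
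\noindent{\bf Claim 1:} We have $\Lip(u_j)\le C\lambda_j$ and $|u_{j+1}-u_j|\le C\omega$. On $Q_0\setminus U_j$ we have $u_{j+1}=u_j$, and $|\nabla u|\le\lambda_j$ almost everywhere. For $Q\in\N_j$,
\begin{equation}\label{incr}
u_j(x_Q)=y_Q+O(s_Q),\qquad u_{j+1}(x_Q)-u_j(x_Q)=-a_Q\log2+O(d_Q).
\end{equation}

\medskip
Since $B_r(x)\subset B_{r+|x-x'|}(x')$, the function $\rho_j$ is $1$-Lipschitz. By \eqref{weak}, $0\le\rho_{j+1}\le\rho_j\le C\omega/\lambda_j$. For $r\ge\rho_j(x)$ the definition gives $\int_{B_r(x)}|\nabla u|\le\lambda_jr^2$. Hence the mean of $u$ over $B_r(x)$, as a function of $(x,r)$, has gradient at most $C\lambda_j$ above the graph of $\rho_j$. It follows that $u_j$ is well defined and $C\lambda_j$-Lipschitz, and that $|u_{j+1}-u_j|\le C\lambda_j\rho_j$.

If $\rho_j(x)>0$, then $\int_{B_r(x)}|\nabla u|>\lambda_jr^2/4$ for some $r$. The dyadic square containing $x$ with side in $[r,2r)$ then satisfies \eqref{stop}. So $\rho_j=0$ on $Q_0\setminus U_j$, which proves the assertions about this set.

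Now let $Q\in\N_j$, and let $\kappa=\int_0^{2\pi}|\Xi|\,d\theta$ for the solution $\Gamma_Q$. Then $\kappa$ is comparable to $s$, and
$$\Big|\int_{B_r(x_Q)}|\nabla u|-\kappa r\Big|\le\ell d\qquad\text{for }r\le20\Lambda\ell .$$
Let $i\in\{j,j+1\}$. By \eqref{max}, radii $r\ge\ell$ do not contribute to $\rho_i(x_Q)$. The arithmetic-geometric mean inequality therefore gives $\rho_i(x_Q)\le\kappa/\lambda_i+\ell d/\kappa$. The radius $r=\kappa/\lambda_i$, which is at most $\pi\Lambda\ell$ by Lemma \ref{necklm}(i), gives $\rho_i(x_Q)\ge\kappa/\lambda_i-2\ell d/\kappa$. Thus
$$\rho_i(x_Q)=\frac\kappa{\lambda_i}\big(1+O(d/s)\big),$$
with a constant independent of $\eps$. We may assume that $\eps$ was chosen so small that this error is at most $\frac12$. Both radii are then comparable to $\ell$. The mean of $\Gamma_Q$ over $B_\rho(x_Q)$ is $a\log\rho$ plus a constant. So \eqref{incr} follows from Lemma \ref{necklm}(i) and Poincar\'e's inequality for $u-\Gamma_Q$. This proves Claim 1.

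\medskip
Next we transport $\varphi$. Let $\varphi_0=c\varphi$, with $c$ so small that $L(p,\varphi_0)\le1$ for all $p$. Suppose $\varphi_j$ is given. For $Q\in\N_j$, let $b_Q$ be the vector of Lemma \ref{transport} for $p_Q$, $a_Q$ and $v=\varphi_j(x_Q)$. On $B_6$ define
\begin{align*}
\beta_j(x)&=\log2\sum_{Q\in\N_j}\Big(1-\frac{2|x-x_Q|}{\Lambda\ell_Q}\Big)_+b_Q,\\
t_j&=\big(L(x,u_{j+1},\varphi_j-\beta_j)-L(x,u_j,\varphi_j)\big)_+,\\
\varphi_{j+1}&=(1-t_j)(\varphi_j-\beta_j),\qquad w_j=\varphi_j-\varphi_{j+1}.
\end{align*}

\noindent{\bf Claim 2:} Each $\varphi_j$ has compact support in $B_2$, and satisfies $L(x,u_j,\varphi_j)\le1$ and $\Lip(\varphi_j)\le C\lambda_j$. Moreover
\begin{gather}
|w_j|\le C(|u_{j+1}-u_j|+|\beta_j|)\le C\omega,\label{wsmall}\\
w_j(x_Q)=b_Q\log2+O(d_Q)\qquad\text{for }Q\in\N_j .\label{wcentre}
\end{gather}

\medskip
Suppose that $L(x,u_j,\varphi_j)\le1$. Then $|\varphi_j|\le C$ and $|b_Q|\le Cs_Q$. The discs $B_Q$ are disjoint, so $|\beta_j|\le C\omega$ and $\Lip(\beta_j)\le C\lambda_j$. The difference in the definition of $t_j$ equals
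\begin{equation}\label{taylor}
\int_0^1\big(L_y\cdot(u_{j+1}-u_j)-L_a\cdot\beta_j\big)\,dt,
\end{equation}
with $L_y,L_a$ evaluated on the segment between the two arguments. This gives $t_j\le C\omega<1$ and \eqref{wsmall}. It follows that
$$L(x,u_{j+1},\varphi_{j+1})\le(1-t_j)^2(1+t_j)\le1 .$$
Since $L_y$ and $L_a$ are Lipschitz, \eqref{taylor} also gives $\Lip(t_j)\le C\lambda_j+C\omega\Lip(\varphi_j)$. Hence
$$\Lip(\varphi_{j+1})\le(1+C\omega)\Lip(\varphi_j)+C\lambda_j .$$
For $C\omega\le\frac12$ this yields $\Lip(\varphi_j)\le C\lambda_j$ for all $j$. We have $b_Q=0$ when $\varphi_j(x_Q)=0$. So at step $j$ the support grows by a distance of at most $C\omega2^{-j}$, and it remains in $B_2$.

At $x_Q$, by \eqref{incr} and $s_Q^2\le d_Q$, the expression \eqref{taylor} equals
$$-\log2\,\big(L_y(p_Q,v)\cdot a_Q+L_a(p_Q,v)\cdot b_Q\big)+O(d_Q),\qquad v=\varphi_j(x_Q).$$
By \eqref{t1} we get $t_j(x_Q)\le Cd_Q$, and \eqref{wcentre} follows. This proves Claim 2.

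\medskip
Let $\zeta$ be a smooth nondecreasing function with $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. Put
$$f_j=\zeta(|\nabla u|/\lambda_j)\,G(x,u,\nabla u)+g,\qquad I_j=\int\varphi_j\cdot f_j .$$

\noindent{\bf Claim 3:} For every $j\ge0$,
$$I_j-I_{j+1}\le C\lambda_j^2|Y_j|+C\sum_{Q\in\N_j}s_Qd_Q+C\omega\lambda_j^2|U_j| .$$

\medskip
Testing the system with $w_j$, we obtain
\begin{equation}\label{step}
I_j-I_{j+1}=\int\varphi_j\cdot(f_j-f_{j+1})-\int\sigma:\nabla w_j-\int w_j\cdot(f-f_{j+1}).
\end{equation}
Both $|f_j-f_{j+1}|$ and $|f-f_{j+1}|$ are at most $C\lambda_j^2$. By Claim 1 and \eqref{wsmall}, $w_j$ vanishes outside $U_j\cup\bigcup_{\N_j}\frac12B_Q$, a set of area at most $C|U_j|$. So the last integral in \eqref{step} is $O(\omega\lambda_j^2|U_j|)$.

For $Q\in\N_j$ choose $\psi_Q\in C_c^\infty(B_Q)$ with $0\le\psi_Q\le1$, $\psi_Q=1$ on $\frac12B_Q$ and $|\nabla\psi_Q|\le C/\ell_Q$. Put $\psi_*=1-\sum_Q\psi_Q$. By Claim 2, $|w_j|\le Cs_Q$ on $B_Q$. Hence the maps $\psi_Qw_j$, which have disjoint supports, and also $\psi_*w_j$, are $C\lambda_j$-Lipschitz. Both $\psi_*w_j$ and $\psi_*\varphi_j\cdot(f_j-f_{j+1})$ vanish almost everywhere outside $Y_j$. Since $Y_j$ is a union of squares of $\F_j$, \eqref{max} gives
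$$\Big|\int\psi_*\varphi_j\cdot(f_j-f_{j+1})\Big|+\Big|\int\sigma:\nabla(\psi_*w_j)\Big|\le C\lambda_j^2|Y_j| .$$

It remains to treat a single $Q\in\N_j$. We have $f_j-f_{j+1}=T(x,u,\nabla u)$, where
$$T(x,y,\xi)=\big(\zeta(|\xi|/\lambda_j)-\zeta(|\xi|/\lambda_{j+1})\big)G(x,y,\xi).$$
This function is bounded by $C\lambda_j^2$. It is $C\lambda_j$-Lipschitz in $\xi$ and $C\lambda_j^2$-Lipschitz in $(x,y)$. By Lemma \ref{necklm}(i), $T(p,\nabla\Gamma)$ vanishes outside $\frac12B_Q$. By homogeneity and \eqref{source},
$$\int_{\R^2}T(p,\nabla\Gamma)\,dx=\int_0^{2\pi}G(p,\Xi)\,d\theta\int_0^\infty\big(\zeta(t)-\zeta(t/2)\big)\frac{dt}t=L_y(p,a)\log2 .$$
The oscillation of $\varphi_j$ on $B_Q$ is at most $Cs$. So replacing $\varphi_j$ by $\varphi_j(x_Q)$, and $T(x,u,\nabla u)$ by $T(p,\nabla\Gamma)$, changes an integral over $B_Q$ by at most $C\lambda_j\ell d+C\lambda_j^2\ell^2(s+\ell)\le Csd$. Thus
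$$\int\psi_Q\varphi_j\cdot(f_j-f_{j+1})=L_y(p,a)\cdot\varphi_j(x_Q)\log2+O(sd).$$
On the other hand, Lemma \ref{necklm}(i), \eqref{flux} and \eqref{wcentre} give
$$-\int\sigma:\nabla(\psi_Qw_j)=L_a(p,a)\cdot w_j(x_Q)+O(sd)=L_a(p,a)\cdot b_Q\log2+O(sd).$$
By \eqref{t2}, the sum of the two main terms is nonpositive. This proves Claim 3.

\medskip
The maps $\varphi_j$ are uniformly bounded, and $f_j\to g$ in $L^1$ because $\nabla u\in L^2$. So $\limsup_j|I_j|\le C\|g\|_{L^1}$. Summing Claim 3, and using Proposition \ref{necks} and \eqref{levels}, we get
$$I_0\le C(\omega E+\omega^2+\|g\|_{L^1}).$$
By \eqref{weak} and the choice of $\lambda_0$,
$$\int|\varphi_0||f-f_0|\le C\lambda_0^{1/2}\int_{\{\varphi\ne0\}}|\nabla u|^{3/2}\le C\omega^{3/2}.$$
The same estimates apply to $-\varphi$. Since $\omega\le E^{1/2}\le1$, the proposition follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}:}
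In the setting of Proposition \ref{key}, apply Lemma \ref{split} on $B_1$. For $0<t<\frac23$, H\"older's inequality gives
$$\|\nabla u\|_{L^{2,\infty}(B_t)}\le C\big(t^{1-2/q'}+E^{1/4}\big)\omega+C\|g\|_{L^1(B_{10})}.$$
This is trivially true also for $\omega=0$. Fix $t$, and decrease $\eps_0$, so that the coefficient of $\omega$ is at most $\frac12$.

Now let $u$ be a weak solution in $\Omega$, and let $\Omega'\Subset\Omega$. By absolute continuity, there is $r_0\in(0,1)$ such that $B_{r_0}(x)\subset\Omega$ and $\int_{B_{r_0}(x)}(|\nabla u|^2+|g|)\le\eps_0$ for all $x\in\Omega'$. By the scaling of Section \ref{special}, for $r\le r_0$,
$$\|\nabla u\|_{L^{2,\infty}(B_{tr/10}(x))}\le\tfrac12\|\nabla u\|_{L^{2,\infty}(B_r(x))}+Cr^{2-2/s}\|g\|_{L^s}.$$
Iteration and \eqref{weak} give an exponent $\alpha_0\in(0,1)$ such that $\int_{B_r(x)}|\nabla u|=O(r^{1+\alpha_0})$, uniformly for $x\in\Omega'$. Morrey's Dirichlet growth theorem shows that $u\in C^{0,\alpha_0}_{loc}(\Omega)$.\hfill$\square$

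\section{The system for maps into a closed manifold}\label{global}

In this section we remove the constraint by extending the integrand.

\medskip
\noindent{\bf Proof of Theorem \ref{manifold}:}
We work on a disc compactly contained in $\Omega$. Let $\chi$ be a smooth cutoff, supported in a tubular neighborhood of $N$, with $0\le\chi\le1$ and $\chi=1$ near $N$. Define $\tilde\beta=\chi\,\Pi^*\beta$ and
$$\tilde F(x,y,\xi)=\chi(y)\big(F(x,\Pi(y),d\Pi_y\xi)+|\xi-d\Pi_y\xi|^2\big)+(1-\chi(y))|\xi|^2 .$$
Then $\tilde F$ satisfies (F1) and (F3). It satisfies (F2) because $|d\Pi_y\xi|^2+|\xi-d\Pi_y\xi|^2\ge\frac12|\xi|^2$. For $v=u+t\varphi$ and $t$ small,
$$\int\tilde F(x,v,\nabla v)\,dx+\int v^*\tilde\beta=\mathcal E(\Pi\circ v)+\int|\nabla v-d\Pi_v\nabla v|^2dx .$$
The last integral is $O(t^2)$, since $d\Pi_u\nabla u=\nabla u$. So $u$ is a critical point of the left hand side without constraint. The first variation of $\int v^*\tilde\beta$ is $\int d\tilde\beta_u(\varphi,\partial_1u,\partial_2u)\,dx$. Hence $u$ solves \eqref{EL} with the integrand $\tilde F$, with $H$ given by $d\tilde\beta$, and with $g=0$. By Theorem \ref{main}, it is locally H\"older continuous.

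If $F$ is smooth and quadratic, then so is $\tilde F$. The system then has the form
$$\dv(A(x,u)\nabla u)=B(x,u)(\nabla u,\nabla u),$$
with $A,B$ smooth and $A$ positive definite. Continuous $W^{1,2}$ solutions of such systems are smooth; see \cite[Ch.~VI]{Gi}.\hfill$\square$

\begin{rem}
The same cutoff shows that, for bounded solutions of \eqref{EL}, the assumptions on $F$ and $H$ are needed only locally in $y$. In particular, every bounded $W^{1,2}$ critical point of \eqref{quad} with smooth positive definite coefficients is smooth.
\end{rem}

\section{An integrand without scale invariance}\label{sharp}

\noindent{\bf Proof of Proposition \ref{example}:}
For $t\ge2$ put
$$h(t)=-te^{-t}\int_2^te^ss^{-3}ds,\qquad b(t)=2t(t-1)h(t).$$
Then $h=O(t^{-2})$ and $h'=-(1-1/t)h-t^{-2}$. Hence $b,b',b''$ are bounded. Let $T(\varrho)$ be the inverse of the function $t\mapsto e^t/t$ on $[2,\infty)$, so that $\varrho T'=T/(T-1)$. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For a large integer $n$ define
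$$F(y,\xi)=\tfrac12|\xi|^2A(y,|\xi|),\qquad A(y,\varrho)=1+\chi(T-n)\,\frac{b(T)}n\,\sin\big(n(y-\log T)\big),$$
with $A=1$ where $T=T(\varrho)$ is not defined. Since $T\ge n$ wherever $A\ne1$,
$$|A-1|+\varrho|A_\varrho|+\varrho^2|A_{\varrho\varrho}|\le C/n .$$
Also $A_y$, $A_{yy}$ and $\varrho A_{y\varrho}$ are bounded. So $F$ satisfies the stated bounds when $n$ is large.

Let $t=\log\frac1{|x|}$ and $u=\log t$. Then $|\nabla u|=e^t/t$, so $u\in W^{1,2}$ near $0$ and $T(|\nabla u|)=t$. For $t>n+1$ we have $A=1$, $A_y=b$ and $\varrho A_\varrho=-b/(t-1)$ along $u$. The Euler-Lagrange equation therefore becomes
$$\Big(\frac1t-h\Big)'=\frac b{2t^2}=\Big(1-\frac1t\Big)h,$$
which is the differential equation for $h$. The flux through $\partial B_r$ has absolute value $2\pi|1/t-h|$, and it tends to zero as $r\to0$. Hence the equation also holds weakly across the origin.\hfill$\square$

\end{document}
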